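\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ma}{\R^{N\times n}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathbf E}
\newcommand{\bL}{\mathbf L}
\newcommand{\kk}{\mathbf k}
\newcommand{\ff}{\mathbf f}
\newcommand{\Br}{\mathfrak D}
\newcommand{\NL}{\mathcal N}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dimH}{dim_{\mathcal H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
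\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{The Size of the Singular Set of Quasiconvex Minima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For strongly quasiconvex integrals with $p$-growth, $1<p<\infty$, the singular set of a minimizer has Hausdorff dimension below the ambient dimension $n$. This is optimal: every value in $[0,n)$ occurs, with smooth autonomous integrands and a fixed number of components. Moreover, a minimizer with polynomial boundary data can be singular at every boundary point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{The results}

This paper determines which Hausdorff dimensions are possible for the singular set of a minimizer of a strongly quasiconvex integral. The question goes back to the partial regularity theorem of Evans \cite{Ev}; see \cite{GiaICM}. Kristensen and Mingione \cite{km07} showed that Lipschitz minimizers have uniformly porous singular sets. De Filippis, Kristensen, Mingione and Strong \cite{DKMS} then obtained $\dimH\Sigma_u\le n-\delta$ for all minimizers when $p\ge2$, with $\delta>0$ depending on the integrand. For smooth, uniformly convex, autonomous integrands the dimension is at most $n-2$. Guerra and Tione \cite{GT} constructed a polyconvex example with codimension exactly two, and recalled the long-standing problem of either improving the bound $n-\delta$ or showing that this cannot be done. We extend the theorem of \cite{DKMS} to all $p>1$, and we prove that it cannot be improved: there is no positive lower bound for $\delta$ in terms of $n,N,p$.

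Let $n,N\ge2$, $1<p<\infty$, let $\Omega\subset\R^n$ be open, and consider
\[
 \mathcal F[v;\Omega]=\int_\Omega F(x,v,Dv)\dd x,\qquad v\colon\Omega\to\R^N .
\]
We write $\jp z=(1+|z|^2)^{1/2}$ and $V(z)=\jp z^{(p-2)/2}z$. Apart from the range of $p$, our hypotheses are those of \cite{DKMS}:
\begin{gather}
 F(x,y,\cdot)\in C^2(\Ma),\qquad \partial_{zz}F\text{ is jointly continuous},\tag{A1}\\
 \nu|z|^p-L\le F(x,y,z)\le L(1+|z|^p),\tag{A2}\\
 |\partial_{zz}F(x,y,z)|\le\Lambda\jp z^{p-2},\tag{A3}\\
 \begin{aligned}
 &\int\bigl[F(x_0,y_0,z_0+D\psi)-F(x_0,y_0,z_0)\bigr]\dd x\\
 &\qquad\ge\lambda\int(1+|z_0|^2+|D\psi|^2)^{\frac{p-2}2}|D\psi|^2\dd x,
 \end{aligned}\tag{A4}\\
 \begin{aligned}
 &|F(x,y,z)-F(x_0,y_0,z)|\\
 &\qquad\le L_0\min\{1,(|x-x_0|+|y-y_0|)^\alpha\}(1+|z|^p).
 \end{aligned}\tag{A5}
\end{gather}
Here $\nu,L,\lambda,\Lambda>0$, $L_0\ge0$, $0<\alpha\le1$, and $\psi\in C^1_c(\R^n;\R^N)$ is arbitrary. We call $F=F(z)$ \emph{strongly polyconvex} if, for some $\eps>0$, the function $F-\eps\jp\cdot^p$ is a convex function of $z$ and its $2\times2$ minors.

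\begin{definition}
A map $u\in W^{1,p}_{\rm loc}(\Omega;\R^N)$ is a \emph{local minimizer} if $\mathcal F[u;B]\le\mathcal F[v;B]$ for all balls $B\Subset\Omega$ and all $v\in u+W^{1,p}_0(B;\R^N)$. A point is \emph{regular} if $Du$ is H\"older continuous near it. The remaining points of $\Omega$ form the \emph{singular set} $\Sigma_u$.
\end{definition}

Let $Q(x,r)$ be the cube with centre $x$ and side $r$, and let $\frac12Q$ be the cube concentric with $Q$ of half the side. We call $Q(x,r)$ \emph{admissible} if $r\le1$ and it lies in a ball $B\Subset\Omega$. By \cite{GG82} (see \cite[Chapter 6]{Giusti}), (A2) provides $q=q(n,N,p,\nu,L)>p$ such that local minimizers satisfy
\begin{equation}\label{gehring}
 \fint_{\frac12Q}\jp{Du}^q\dd x\le c\Bigl(\fint_Q\jp{Du}^p\dd x\Bigr)^{q/p}
\end{equation}
on admissible cubes.

\begin{theorem}\label{upper}
Let $1<p<\infty$ and let $u$ be a local minimizer under \textup{(A1)--(A5)}. There is $s_0=s_0(n,N,p,\Lambda/\lambda)>0$ such that, with $\sigma=\min\{\alpha,q-p\}$ and $s_*=\min\{s_0,\sigma/2\}$,
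\[
 V(Du)\in W^{s,2}_{\rm loc},\qquad Du\in W^{2s/\max\{p,2\},\,p}_{\rm loc}\qquad\text{for }0<s<s_* .
\]
If $R\le1$ and $B(x_0,2\sqrt nR)\Subset\Omega$, the Gagliardo seminorm obeys
\begin{equation}\label{mainest}
 [V(Du)]^2_{s,2;Q(x_0,R)}\le\frac c{R^{2s}}\int_{Q(x_0,4R)}\bigl(\jp{Du}^p+R^\sigma\jp{Du}^q\bigr)\dd x,
\end{equation}
where $c$ depends on $s$ and the structural constants. Finally,
\[
 \dimH\Sigma_u\le n-2s_*<n .
\]
\end{theorem}

In the opposite direction, the singular set can be prescribed. The only substantial requirement is a local John condition on its complement.

\begin{definition}\label{acc}
Let $\Sigma\subset\R^n$ be compact and nonempty, with empty interior, and put $\delta(x)=\dist(x,\Sigma)$. We call $\Sigma$ \emph{accessible} if there is $\kappa\in(0,1)$ such that each $x$ with $0<\delta(x)<\kappa$ is the initial point of a curve $\gamma\colon[0,1]\to\R^n\setminus\Sigma$ with
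\[
 \delta(\gamma(1))\ge\kappa,\qquad \delta(\gamma(t))\ge\kappa|\gamma(t)-x|\quad\text{for all }t .
\]
\end{definition}

\begin{theorem}\label{lower}
For each $n\ge2$ there is $N_0(n)$ with the following property. Let $N\ge N_0(n)$, $1<p<\infty$, and let $\Sigma$ be an accessible subset of a bounded open set $\Omega\subset\R^n$. Then there are an integrand $F=F(z)\in C^\infty(\Ma)$ satisfying \textup{(A1)--(A5)}, strongly polyconvex if $p\ge2$, and a Lipschitz map $u\colon\Omega\to\R^N$ such that:
\begin{enumerate}
\item for each open $U\subset\Omega$, $u$ is the unique minimizer of $\mathcal F[\,\cdot\,;U]$ in $u+W^{1,p}_0(U;\R^N)$;
\item $u$ is smooth in $\Omega\setminus\Sigma$, and $\Sigma_u=\Sigma$;
\item on $\Sigma$, the map $u$ agrees with a polynomial of degree two.
\end{enumerate}
\end{theorem}

\begin{corollary}[The possible dimensions]\label{dims}
Fix $n\ge2$, $N\ge N_0(n)$ and $1<p<\infty$. The Hausdorff dimensions of the nonempty singular sets of local minimizers under \textup{(A1)--(A5)} are exactly the numbers in $[0,n)$. Each is attained by a Lipschitz minimizer of a smooth autonomous integrand, strongly polyconvex if $p\ge2$. Moreover, there is no $s=s(n,N,p)>0$ such that $V(Du)\in W^{s,2}_{\rm loc}$ for all these minimizers.
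\end{corollary}

\begin{corollary}[No regular boundary point]\label{bdry}
Let $D\subset\R^n$ be a bounded Lipschitz domain, for instance a ball. For $N,p$ as above there are an integrand as in Theorem \ref{lower} and quadratic polynomial boundary data whose unique minimizer $u$ is Lipschitz and smooth in $D$, while $Du$ has no limit at any point of $\partial D$.
\end{corollary}

\begin{remark}[Comparison with earlier results]
For $p\ge2$, Theorem \ref{upper} is the theorem of \cite{DKMS}, with a different $s_0$. For $p<2$ partial regularity is known \cite{CFM,Beck}, but we know of no earlier dimension bound under these hypotheses. Corollary \ref{dims} also shows that the dimension bound of \cite{km07} is optimal. Corollary \ref{bdry} contrasts with the convex case, in which almost every boundary point is regular under suitable H\"older assumptions \cite{km10}. For quasiconvex integrals there is a criterion for a boundary point to be regular (see \cite{Beck}); the corollary shows that it may hold nowhere.
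\end{remark}

\begin{remark}[Origins of the arguments]
As in \cite{DKMS}, Theorem \ref{upper} comes from integrating a Caccioppoli inequality over the centres of cubes and comparing scales. We replace the Dorronsoro estimates used there by the exact additivity of an excess, see \eqref{add}, which holds for every $p>1$.

From \cite{GT} we take the plan of making $u$ a zero energy state of an integrand built from polyaffine supporting functions. Proposition \ref{ext} is a version of their extension result for sets that need not be manifolds. The use of quadratic null Lagrangians that are positive on differences of gradients goes back to \v Sver\'ak and Yan \cite{SY}. Our map is of a different kind from those of \cite{GT,SY}: it is a sum of bumps over a Whitney decomposition. Its gradient records the position and the combinatorial type of the current cube. Types of neighbouring cubes can be chosen independently because of a failure of unique continuation, which we obtain by the method of Pli\'s \cite{Plis}.
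\end{remark}

\begin{remark}[What is not proved]
The number $N_0(n)$ is large, and we give no examples for small $N$, such as $N=2$. Accessible sets are porous, as they must be by \cite{km07}, but we do not know whether every compact uniformly porous set is the singular set of a Lipschitz minimizer.
\end{remark}

\section{Preliminaries and known estimates}

We write $(g)_Q=\fint_Qg\dd x$. Constants $c,C$ may change from line to line.

\subsection{Useful inequalities}
For $a\ge0$ let $\phi_a(t)=\int_0^t(1+a+\tau)^{p-2}\tau\dd\tau$. This function is convex and increasing. It satisfies $\phi_a(bt)\le b\phi_a(t)$ for $0\le b\le1$ and $\phi_a(bt)\le b^{\max\{p,2\}}\phi_a(t)$ for $b\ge1$. Set
\[
 \Br(z,z_0)=\jp z^p-\jp{z_0}^p-p\jp{z_0}^{p-2}z_0\cdot(z-z_0).
\]
With constants depending only on $n,N,p$, one has (see \cite{DE})
\begin{equation}\label{equiv}
 \begin{split}
 \Br(z,z_0)&\approx|V(z)-V(z_0)|^2\approx\phi_{|z_0|}(|z-z_0|)\\
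 &\approx|z-z_0|^2\int_0^1\jp{z_0+t(z-z_0)}^{p-2}\dd t\\
 &\approx(1+|z_0|+|z-z_0|)^{p-2}|z-z_0|^2 .
 \end{split}
\end{equation}
Our excess is the defect in Jensen's inequality,
\[
 \E(Q)=\fint_Q\jp{Du}^p\dd x-\jp{(Du)_Q}^p,\qquad \E(x,r)=\E(Q(x,r)).
\]
Directly from the definitions, for every $z_0\in\Ma$,
\begin{equation}\label{pyth}
 \fint_Q\Br(Du,z_0)\dd x=\E(Q)+\Br((Du)_Q,z_0).
\end{equation}

\begin{lemma}\label{interp}
Let a cube $Q$ of side $r$ be divided into $m^n$ equal cubes $Q_i$, let $v\in W^{1,p}(Q;\R^N)$ have mean zero, and let $\phi=\phi_a$. Then, with $c=c(n,p)$,
\[
 \fint_Q\phi\Bigl(\frac{|v|}r\Bigr)\dd x\le\frac c{m^n}\sum_i\phi(|(Dv)_{Q_i}|)+\frac cm\fint_Q\phi(|Dv|)\dd x .
\]
\end{lemma}

\begin{proof}
Take $r=1$ and put $v_i=(v)_{Q_i}$. Poincar\'e's inequality gives
\[
 \fint_{Q_i}\phi(|v-v_i|)\dd x\le c\fint_{Q_i}\phi\Bigl(\frac{|Dv|}m\Bigr)\dd x\le\frac cm\fint_{Q_i}\phi(|Dv|)\dd x.
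\]
The $v_i$ have average zero, so by Jensen's inequality it remains to bound the average of $\phi(|v_i-v_l|)$ over all pairs $i,l$. Changing one coordinate at a time, we may average only over pairs in a common row, say parallel to $e_1$. Let $f(t)$ be the mean of $v$ over the section $x_1=t$ of that row. Across a cube $Q_k$ of the row, $f$ changes by $m^{-1}(\partial_1v)_{Q_k}$. Within $Q_k$ it differs from $v_k$ by at most $m^{-1}(|Dv|)_{Q_k}$. Hence
\[
 |v_i-v_l|\le\frac1m\sum_{Q_k\text{ in the row}}|(Dv)_{Q_k}|+\frac{(|Dv|)_{Q_i}+(|Dv|)_{Q_l}}m .
\]
Apply $\phi$, use Jensen's inequality, and average.
\end{proof}

\subsection{Caccioppoli inequality}
The next estimate is due in essence to Evans \cite{Ev}. We follow the proof in \cite{DKMS}, which with $\phi_a$ as above works for all $p>1$.

\begin{lemma}\label{cacc}
Let $u$ be as in Theorem \ref{upper} and let $Q=Q(x,r)$ be admissible. Put $a=(u)_Q$, $A=(Du)_Q$ and $v(y)=u(y)-a-A(y-x)$. Then
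\[
 \int_{\frac12Q}\phi_{|A|}(|Dv|)\dd y\le c\int_Q\phi_{|A|}\Bigl(\frac{|v|}r\Bigr)\dd y+c_0r^\sigma\int_Q\jp{Du}^q\dd y,
\]
where $c=c(n,N,p,\Lambda/\lambda)$ and $c_0$ depends on the structural constants.
\end{lemma}

\begin{proof}
Write $\phi=\phi_{|A|}$, $F_0=F(x,a,\cdot)$ and $H(z)=F_0(A+z)-F_0(A)-F_0'(A)z$. By (A3) and \eqref{equiv}, $|H(z)|\le c\Lambda\phi(|z|)$. For $r/2\le t<t'\le r$ take a cut-off $\eta$ between $Q(x,t)$ and $Q(x,t')$ with $|D\eta|\le c/(t'-t)$. Let $\psi=\eta v$ and $w=u-\psi$. By (A4), which extends to $\psi$ by density,
\begin{align*}
 \frac\lambda c\int\phi(|D\psi|)\le\int H(D\psi)
 &=\int_{Q(x,t')}\bigl[H(D\psi)-H(Dv)+H(Dv-D\psi)\bigr]\\
 &\quad+\int_{Q(x,t')}\bigl[F_0(Du)-F_0(Dw)\bigr].
\end{align*}
The first integrand on the right vanishes on $Q(x,t)$. Elsewhere it is at most $c\Lambda[\phi(|Dv|)+\phi(|v|/(t'-t))]$.

For the second, let $b=1+|Du|+|A|+|v|/r$. Then $|u-a|+|w-a|\le crb$ and $|Dw|\le crb/(t'-t)$. We use minimality, (A5) and $\min\{1,\tau^\alpha\}\le\tau^\sigma$. This bounds the second integral by
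\[
 cL_0r^\sigma\Bigl(\frac r{t'-t}\Bigr)^p\int_Qb^{p+\sigma}\dd y\le cL_0r^\sigma\Bigl(\frac r{t'-t}\Bigr)^p\int_Q\jp{Du}^q\dd y,
\]
where Poincar\'e's inequality and $p+\sigma\le q$ were used. Hole filling and the iteration lemma \cite[Lemma 6.1]{Giusti} finish the proof.
\end{proof}

\subsection{Null Lagrangians}
Let $\NL$ be the linear span of the $2\times2$ minors, regarded as quadratic forms on a space of matrices. If $\omega\in\NL$, then $\int\omega(D\psi)\dd x=0$ for compactly supported Lipschitz $\psi$. Also $Z\mapsto\omega(SZT)$ belongs to $\NL$ for fixed matrices $S,T$.

A linear space of matrices is called \emph{rigid} if some $\omega\in\NL$ is positive on its nonzero elements. Subspaces of rigid spaces are rigid, and so are products of rigid spaces placed in different rows. We shall often use Finsler's lemma, which follows from compactness of the unit sphere:
\begin{itemize}
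\item[(F)] Let $\omega_1,\omega_2$ be quadratic forms and $\mathcal Z$ a closed cone. If $\omega_1\ge0$ on $\mathcal Z$, and $\omega_2>0$ at the nonzero points of $\mathcal Z\cap\{\omega_1=0\}$, then $M\omega_1+\omega_2>0$ on $\mathcal Z\setminus\{0\}$ for large $M$.
\end{itemize}
For $Z\in\R^{n\times n}$ let $\tr_2Z=\sum_{i<l}(Z_{ii}Z_{ll}-Z_{il}Z_{li})$, so that $\tr_2\in\NL$. The polynomial $\kk(\xi)=\xi_1\xi-\frac12|\xi|^2e_1$ has the gradient $D\kk(\xi)=\xi_1I+\xi\otimes e_1-e_1\otimes\xi$, which is linear in $\xi$. We have
\begin{equation}\label{killing}
 D\kk(\xi)e_1=\xi,\qquad \tr_2D\kk(\xi)\ge|\xi|^2,\qquad\tr_2(tI)\ge t^2 .
\end{equation}
In particular $D\kk(\R^n)$ is rigid.

\section{Decay of the excess and the proof of Theorem \ref{upper}}

Divide an admissible cube $Q$ of side $r$ into $m^n$ equal cubes $Q_i$, and let $A=(Du)_Q$, $A_i=(Du)_{Q_i}$. By \eqref{pyth},
\begin{equation}\label{add}
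 \E(Q)-\frac1{m^n}\sum_i\E(Q_i)=\frac1{m^n}\sum_i\Br(A_i,A).
\end{equation}
Lemmas \ref{cacc} and \ref{interp}, together with \eqref{equiv}, give
\begin{equation}\label{key}
 \fint_{\frac12Q}\Br(Du,A)\dd y\le\frac{c_1}{m^n}\sum_i\Br(A_i,A)+\frac{c_1}m\E(Q)+c_0r^\sigma\fint_Q\jp{Du}^q\dd y .
\end{equation}
The constants $c_1=c_1(n,N,p,\Lambda/\lambda)$ and $c_0$ do not depend on $m$.

We first deduce the classical criterion for regularity by the usual blow-up argument, so as to have it under exactly our hypotheses.

\begin{lemma}\label{epsreg}
If $\fint_{Q(x_0,r)}|V(Du)-V(z_0)|^2\dd y\to0$ as $r\to0$ for some $z_0$, then $x_0$ is regular.
\end{lemma}

\begin{proof}
Let $x$ range over a compact neighbourhood of $x_0$ and put $\mathcal E(x,r)=\E(x,r)+r^{\sigma/2}$. We claim that for each $M$ there is $C_M$, and for each $\tau\in(0,1/8)$ there is $\eps>0$, such that
\[
 |(u)_{Q(x,r)}|+|(Du)_{Q(x,r)}|\le M\quad\text{and}\quad\mathcal E(x,r)<\eps
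\]
imply $\E(x,\tau r)\le C_M\tau^2\mathcal E(x,r)$.

Consider cubes $Q(x_k,r_k)$ with $\eps_k^2:=\mathcal E(x_k,r_k)\to0$, on which the means $a_k,A_k$ of $u,Du$ obey the bound $M$. It suffices to show that $\limsup\eps_k^{-2}\E(x_k,\tau r_k)\le C(M)\tau^2$ along a subsequence. We may assume that $(x_k,a_k,A_k)$ converges. On $Q(0,1)$ let
\[
 v_k(y)=\frac{u(x_k+r_ky)-a_k-r_kA_ky}{r_k\eps_k}.
\]
Then $\int\phi_0(\eps_k|Dv_k|)\le C(M)\eps_k^2$. So we may assume that $v_k\rightharpoonup v$ in $W^{1,\min\{p,2\}}$, with $\|Dv\|_{L^1}\le C(M)$.

Let $F_k=F(x_k,a_k,\cdot)$ and $\psi\in C^\infty_c(Q(0,1/2);\R^N)$. By \eqref{gehring}, freezing the coefficients as in Lemma \ref{cacc} costs $O(r_k^\sigma)=O(\eps_k^4)$. Minimality therefore gives
\[
 \int\bigl[F_k(A_k+\eps_kDv_k+\eps_kD\psi)-F_k(A_k+\eps_kDv_k)\bigr]\dd y\ge-C\eps_k^4 .
\]
Let $\mathcal A=\lim F_k''(A_k)$ and $Z_k=Dv_k+tD\psi$, $0\le t\le1$. Then
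\[
 \eps_k^{-1}[F_k'(A_k+\eps_kZ_k)-F_k'(A_k)]-\mathcal AZ_k\to0\quad\text{in }L^1,
\]
uniformly in $t$. Indeed, where $\eps_k|Z_k|\le\eta$ with $\eta$ small we use (A1). Elsewhere (A3) bounds the expression by $C_\eta\phi_0(\eps_k|Z_k|)/\eps_k$, whose integral is $O(\eps_k)$. Dividing by $\eps_k^2$, we obtain $\int\mathcal A(Dv+\frac12D\psi)\cdot D\psi\ge0$ for all $\psi$, and hence $\dv\mathcal ADv=0$ in $Q(0,1/2)$. By (A4), $\mathcal A$ satisfies the Legendre--Hadamard condition, so $|D^2v|\le C(M)$ on $Q(0,1/4)$.

Now apply \eqref{key} on $Q(x_k,2\tau r_k)$. Means of $Dv_k$ over fixed cubes converge, and $\E(x_k,2\tau r_k)\le(2\tau)^{-n}\eps_k^2$ by \eqref{pyth}. Thus
\[
 \limsup_k\eps_k^{-2}\E(x_k,\tau r_k)\le C(M)\tau^2+c_1(2\tau)^{-n}m^{-1}.
\]
Letting $m\to\infty$ proves the claim.

By hypothesis, \eqref{pyth} and Poincar\'e's inequality, $\mathcal E(x_0,r)\to0$ and the means of $u$ and $Du$ over $Q(x_0,r)$ stay bounded. Let $M$ exceed this bound by $2$, and fix $\tau$ with $C_M\tau^2+\tau^{\sigma/2}\le1/2$. For $r$ small and $x$ near $x_0$, induction gives $\mathcal E(x,\tau^kr)\le2^{-k}\mathcal E(x,r)$. The bound $M$ persists, because the means change by at most $C\mathcal E(x,\tau^kr)^{1/2}+C\tau^kr$ at step $k$. By Campanato's theorem $V(Du)$, and hence $Du$, is H\"older continuous near $x_0$.
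\end{proof}

If $g\in W^{s,2}_{\rm loc}$ with $0<s<1$, then $g$ has an $L^2$-Lebesgue point at every point outside a set of dimension at most $n-2s$; see \cite{min03}. As $V$ is bijective, Lemma \ref{epsreg} yields
\begin{equation}\label{dimred}
 V(Du)\in W^{s,2}_{\rm loc}\quad\Longrightarrow\quad\dimH\Sigma_u\le n-2s .
\end{equation}

\begin{proof}[Proof of Theorem \ref{upper}]
Fix a multiple $m$ of $4$ with $m\ge2c_1$. For $0<r\le R$ let
\[
 \mathbf J(r)=\int_{Q(x_0,R+2r)}\E(x,r)\dd x .
\]
Take $Q=Q(x,r)$ in \eqref{key}. By \eqref{pyth}, the left-hand side is at least the average of $\E(Q_i)$ over those $Q_i$ that lie in $\frac12Q$. Insert \eqref{add} on the right, and integrate over $x\in Q(x_0,R+2r)$. For each $i$, the centre of $Q_i$ then sweeps out a set containing $Q(x_0,R+2r/m)$. Hence
\[
 \mathbf J(r/m)\le c_1\bigl[\mathbf J(r)-\mathbf J(r/m)\bigr]+\tfrac12\mathbf J(r)+c_0r^\sigma\int_{Q(x_0,4R)}\jp{Du}^q\dd x .
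\]
Define $s_0>0$ by $m^{-2s_0}=(c_1+\frac12)/(c_1+1)$. We have proved
\[
 \mathbf J(r/m)\le m^{-2s_0}\mathbf J(r)+c_0r^\sigma\int_{Q(x_0,4R)}\jp{Du}^q\dd x.
\]
Also $\mathbf J(R)\le\int_{Q(x_0,4R)}\jp{Du}^p$. With $r_k=m^{-k}R$ and $s<s_*$, iteration shows that $\sum_{k\ge0}r_k^{-2s}\mathbf J(r_k)$ is bounded by the right-hand side of \eqref{mainest}.

If $y,y'\in Q(x_0,R)$ and $|y-y'|_\infty\le r/2$, the centres $x$ with $y,y'\in Q(x,r)$ fill a subset of $Q(x_0,R+2r)$ of measure at least $(r/2)^n$. So by \eqref{equiv} the integral of $|V(Du(y))-V(Du(y'))|^2$ over such pairs is at most $cr^n\mathbf J(r)$. Sum over the shells $r_{k+1}<2|y-y'|_\infty\le r_k$, and estimate the remaining pairs by $cR^{-2s}\int|V(Du)|^2$. This gives \eqref{mainest}, and the dimension bound follows from \eqref{dimred}.

For $p\ge2$ the assertion on $Du$ follows from $|z-z_0|^p\le c|V(z)-V(z_0)|^2$. For $p<2$ we use $|z-z_0|^2\le c|V(z)-V(z_0)|^2(\jp z+\jp{z_0})^{2-p}$ and H\"older's inequality, which give $Du\in W^{s',p}_{\rm loc}$ for all $s'<s$.
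\end{proof}

\section{Integrands with a prescribed zero set}

\begin{proposition}\label{ext}
Let $K\subset\Ma$ be compact and nonempty, and let $h\in C^\infty(\Ma)$ be nonnegative and vanish on $K$. Assume:
\begin{enumerate}
\item[(a)] if $\mu$ is a probability measure on $K$ with barycentre $A$, and $\int\omega\dd\mu=\omega(A)$ for all $\omega\in\NL$, then $\mu=\delta_A$;
\item[(b)] for each $A\in K$ there is $\omega\in\NL$ that is positive at all nonzero points of $K-A$ and of $\ker h''(A)$.
\end{enumerate}
Then for every $p>1$ there is $F\in C^\infty(\Ma)$ satisfying \textup{(A1)--(A5)}, with $F\ge0$ and $\{F=0\}=K$. If $p\ge2$, then $F$ is strongly polyconvex.
\end{proposition}

\begin{proof}
\emph{Step 1: A polyconvex function with zero set $K$.}
Let $\mathbf M(X)$ be the list of entries and $2\times2$ minors of $X$, and let $\mathcal C$ be the convex hull of $\mathbf M(K)$. Write $\mathcal C$ as a countable intersection of closed balls $\overline B(y_i,R_i)$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi',\chi''>0$ on $(0,\infty)$. If $\eps_i>0$ decay fast enough, then
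\[
 f(y)=\sum_i\eps_i\chi(|y-y_i|^2-R_i^2)
\]
is smooth, convex and nonnegative, has zero set $\mathcal C$, and has positive definite Hessian outside $\mathcal C$. By (a), $P=f\circ\mathbf M$ has zero set $K$. Put
\begin{align*}
 \mathcal R_P(A,B)&=P(B)-P(A)-f'(\mathbf M(A))\cdot(\mathbf M(B)-\mathbf M(A))\ge0,\\
 \mathcal R_h(A,B)&=h(B)-h(A)-h'(A)(B-A).
\end{align*}
Note that $P(B)-P(A)-P'(A)(B-A)=\mathcal R_P(A,B)+\omega^P_A(B-A)$, where $\omega^P_A\in\NL$ depends continuously on $A$.

\emph{Step 2: Strong polyconvexity on a ball.}
Choose $R$ with $K\subset\{|X|<R\}$, and let $\mathfrak B=\{|X|\le R+1\}$. We claim that for each $A_0\in\mathfrak B$ there are $\omega\in\NL$ and $k\in\mathbb N$ such that
\begin{equation}\label{local}
 \mathcal R_h(A,B)+k\mathcal R_P(A,B)+\omega(B-A)\ge k^{-1}|B-A|^2
\end{equation}
for all $A,B\in\mathfrak B$ with $|A-A_0|<1/k$.

If $A_0\notin K$, then $f''$ is positive definite near $\mathbf M(A_0)$. Hence $\mathcal R_P(A,B)\ge c|B-A|^2$ for $A$ near $A_0$ and $B\in\mathfrak B$, and we can take $\omega=0$.

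If $A_0\in K$, take $\omega$ from (b). By (F), after multiplying $\omega$ by a small positive number, $\frac12h''(A_0)+\omega$ is positive definite. Suppose that \eqref{local} fails for every $k$, at $A_k\to A_0$ and (along a subsequence) $B_k\to B$. Then $P(B)=\lim\mathcal R_P(A_k,B_k)=0$, so $B\in K$ and $\mathcal R_h(A_0,B)=0$. If $B\ne A_0$, we get $\omega(B-A_0)\le0$, contrary to (b). If $B=A_0$, we divide by $|B_k-A_k|^2$ and contradict positive definiteness. The claim follows.

By a finite covering there are $k$, $\lambda_0>0$ and a bounded family $\omega_A\in\NL$ such that $F_0=h+kP$ satisfies, for $A,B\in\mathfrak B$,
\begin{equation}\label{supp}
 F_0(B)\ge F_0(A)+F_0'(A)(B-A)+\omega_A(B-A)+\lambda_0|B-A|^2 .
\end{equation}

\emph{Step 3: Lowering the growth.}
Let $T_1=\operatorname{diam}\mathfrak B$. We find functions $\Xi_A$, $A\in\mathfrak B$, such that, uniformly in $A$,
\begin{equation}\label{Xi}
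 \begin{gathered}
 \int\Xi_A(D\psi)\dd x\ge0\quad\text{for }\psi\in C^1_c,\qquad \Xi_A(Z)\le C\jp Z^p,\\
 \Xi_A(Z)\le\omega_A(Z)+\tfrac12\lambda_0|Z|^2\quad\text{for }|Z|\le T_1 .
 \end{gathered}
\end{equation}
For $p\ge2$ take $\Xi_A=\omega_A$. For $p<2$ we use Lipschitz truncation \cite{AF}, in the spirit of \cite{Zhang}. For each $\tau>0$ it provides a compactly supported $\psi_\tau$ with $|D\psi_\tau|\le c\tau$, such that $D\psi_\tau=D\psi$ and $|D\psi|\le\tau$ outside a set of measure at most $c\tau^{-1}\int_{\{|D\psi|>\tau/2\}}|D\psi|$. Since $\int\omega_A(D\psi_\tau)=0$,
\[
 \Bigl|\int_{\{|D\psi|\le\tau\}}\omega_A(D\psi)\dd x\Bigr|\le C\tau\int_{\{|D\psi|>\tau/2\}}|D\psi|\dd x .
\]
Average this over $\tau\in[T_1,T_2]$ with respect to $\mathrm d\tau/\tau$. We obtain
\[
 \Bigl|\int\eta(|D\psi|)\omega_A(D\psi)\dd x\Bigr|\le\frac C{\log(T_2/T_1)}\int\min\{|D\psi|^2,T_2|D\psi|\}\dd x,
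\]
where $0\le\eta\le1$, $\eta=1$ on $[0,T_1]$ and $\eta=0$ on $[T_2,\infty)$. For large $T_2$, the choice $\Xi_A(Z)=\eta(|Z|)\omega_A(Z)+\frac12\lambda_0\min\{|Z|^2,T_2|Z|\}$ satisfies \eqref{Xi}.

\emph{Step 4: Gluing.}
By \eqref{supp} and \eqref{Xi}, for small $\lambda_1>0$ the functions
\[
 \ell_A(B)=F_0(A)+F_0'(A)(B-A)+\Xi_A(B-A)+\lambda_1\Br(B,A),\qquad A\in\mathfrak B,
\]
satisfy $\ell_A\le F_0$ on $\mathfrak B$ and $\ell_A\le C\jp\cdot^p$ everywhere. Let $G(X)=T(\jp X^p-\jp R^p)$, with $T\ge\lambda_1$ so large that
\begin{itemize}
\item $G\le-1$ on $K$;
\item $G\ge F_0+1$ near $\partial\mathfrak B$;
\item $G\ge\ell_A+1$ outside $\mathfrak B$, for every $A\in\mathfrak B$.
\end{itemize}
Let $\mathfrak m(a,b)=\frac12(a+b+\varsigma(a-b))$, where $\varsigma$ is smooth and convex with $\varsigma(t)=|t|$ for $|t|\ge1$. Then $\mathfrak m$ is convex, and its partial derivatives are nonnegative with sum $1$. Also $\mathfrak m(a,b)\ge\max\{a,b\}$, with equality if $|a-b|\ge1$. Define $F=\mathfrak m(F_0,G)$ on $\mathfrak B$ and $F=G$ elsewhere. Then $F$ is smooth and nonnegative, has zero set $K$, and satisfies (A1)--(A3) and (A5).

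If $A\in\mathfrak B$, then $F\ge\mathfrak m(\ell_A,G)$ everywhere. By convexity of $\mathfrak m$, with $a=\partial_1\mathfrak m(F_0(A),G(A))\in[0,1]$,
\[
 F(B)\ge F(A)+F'(A)(B-A)+a\,\Xi_A(B-A)+\lambda_1\Br(B,A)
\]
for all $B$. If $A\notin\mathfrak B$, the same holds without the term $\Xi_A$, because $F\ge G$ with equality near $A$. Integration gives (A4), by \eqref{Xi} and \eqref{equiv}. For $p\ge2$ the inequality shows that $F-\lambda_1\jp\cdot^p$ is a supremum of affine functions of $\mathbf M$, with bounded coefficients in front of the minors. So $F$ is strongly polyconvex.
\end{proof}

\section{A compactly supported solution of an elliptic system}

Pli\'s \cite{Plis} showed that elliptic equations with smooth coefficients can have compactly supported solutions. We need a first order version with no lower order terms, in which ellipticity is certified by null Lagrangians. The passage from one frequency to the next in Step 2 is his idea.

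\begin{lemma}\label{plis}
Let $\psi\in C_c^\infty(\R^n;\R^n)$ and $n_0=n+576$. There are a map $\Phi\in C^\infty_c(\R^n;\R^{n_0})$, whose first $n$ components are $\psi$, and linear maps $\bL(x)$ on $\R^{n_0\times n}$, depending smoothly on $x\in\R^n$, such that for all $x$
\[
 \bL(x)D\Phi(x)=0\qquad\text{and}\qquad\ker\bL(x)\text{ is rigid}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Exact solutions on a cylinder.}
The Schwartz function $y(t)=\int_\R e^{\ii t\zeta-\zeta^4/4}\dd\zeta$ is real, solves $y'''=ty$ and has $y(0)>0$. By uniqueness for this equation, $(y,y',y'')$ never vanishes. For $k\ge1$ put
\[
 \rho=\rho_k=k^{1/8},\qquad s_k=-1/\rho_k,\qquad Y_k(s)=y(\rho^{10}(s-s_k)).
\]
Then $Y_k'''=(\rho^{40}s+\rho^{39})Y_k$. For $(s,\theta)\in\R\times(\R/2\pi\mathbb Z)$ let
\[
 U=(U_1,U_2,U_3)=e^{k^2(\ii\theta-s)}\bigl(Y_k,\rho^{-14}Y_k',\rho^{-28}Y_k''\bigr).
\]
With $\mathcal L=\partial_s-\ii\partial_\theta$ we have $-\ii\partial_\theta U=\rho^{16}U$ and
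\[
 \mathcal LU_1=\rho^{14}U_2,\qquad\mathcal LU_2=\rho^{14}U_3,\qquad\mathcal LU_3=(\rho^{12}s+\rho^{11})U_1 .
\]
Let $W^k=(U,\rho U,\dots,\rho^{15}U)\in\mathbb C^{48}$. For $0\le j\le15$, the vector $\mathcal L(\rho^jU)$ is a combination of entries of $\rho^{j+l}U$, $l\in\{11,12,14\}$. If $j+l\le15$, these are entries of $W^k$. Otherwise $\rho^{j+l}U=-\ii\partial_\theta(\rho^{j+l-16}U)$, and $0\le j+l-16<j$. Thus
\begin{equation}\label{system}
 \mathcal LW^k=\mathcal A(s)\partial_\theta W^k+\mathcal B(s)W^k .
\end{equation}
Here $\mathcal A,\mathcal B$ are affine in $s$ and independent of $k$, and $\mathcal A$ is strictly lower triangular.

\emph{Step 2: Passing from one frequency to the next.}
Note that $s_{k+1}-s_k\approx k^{-9/8}=\rho_k^{-9}$. Fix $b>0$ with $y\ge y(0)/2$ on $[-2b,2b]$, and let $k\ge k_0$ with $k_0$ large. Choose cut-offs $\chi_k(s)$ supported in $[s_{k-1},s_{k+1}]$ and equal to $1$ on $[s_{k-1}+b\rho_k^{-10},s_{k+1}-b\rho_k^{-10}]$, with each derivative bounded by a power of $k$. Define $a_k>0$ by $a_{k_0}=1$ and $a_{k+1}e^{-(k+1)^2s_k}=a_ke^{-k^2s_k}$. For $s>s_{k_0+1}$ set
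\[
 W=\Bigl(\sum_{k\text{ even}}a_k\chi_kW^k,\ \sum_{k\text{ odd}}a_k\chi_kW^k\Bigr)\in\mathbb C^{96}.
\]
In each sum at most one term is nonzero at any point. So $W\ne0$ for $s<0$, and $W=0$ for $s\ge0$.

The numbers $\alpha_k=a_ke^{-k^2s_k}$ satisfy $\alpha_{k+1}=\alpha_ke^{-(k+1)^2(s_{k+1}-s_k)}$, whence $\alpha_k\le Ce^{-ck^{15/8}}$. On $\supp\chi_k$ we have $a_ke^{-k^2s}\le\alpha_ke^{Ck^{7/8}}$, and derivatives only cost powers of $k$. Therefore $W$ is smooth across $s=0$.

Both halves of $W$ solve \eqref{system} up to the errors $a_k\chi_k'W^k$. Such an error is supported within distance $b\rho_k^{-10}$ of the points $s_l$, $l=k\pm1$. Near $s_l$, on this support, the following hold:
\begin{itemize}
\item the first entry of the other half of $W$ is $w=a_le^{l^2(\ii\theta-s)}Y_l$, and $Y_l\ge y(0)/2$;
\item the ratio $a_ke^{-k^2s}/(a_le^{-l^2s})$ is bounded, since $k(s_{k+1}-s_{k-1})\to0$;
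\item $\rho_k^{10}|s-s_k|\ge c\rho_k$, so every derivative of $Y_k$ is $O(k^{-M})$ for all $M$.
\end{itemize}
Hence the quotient $a_k\chi_k'W^k/w$ and all its derivatives are $O(k^{-M})$ for all $M$. Adding these quotients to the zero order coefficient, we find
\begin{equation}\label{system2}
 \partial_sW-\ii\partial_\theta W-\mathcal A(s)\partial_\theta W=\widetilde{\mathcal B}(s,\theta)W .
\end{equation}
Here $\widetilde{\mathcal B}$ is smooth, also across $s=0$, and $\mathcal A$ acts on each half separately.

Regard pairs $(S,T)\in\mathbb C^{96}\times\mathbb C^{96}$ as real $192\times2$ matrices. The space $\{S-\ii T=\mathcal AT\}$ is rigid. Indeed, on its subspace where the entries of $S,T$ with index less than $j$ vanish, we have $S_j=\ii T_j$. There the minor $\operatorname{Im}(S_j\overline{T_j})$ equals $|T_j|^2$, so it is nonnegative and vanishes exactly on the next such subspace. Downward induction on $j$ and (F) give rigidity.

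\emph{Step 3: A solid torus.}
Let $\mathcal O$ be the circle of radius $2$ about the origin in the $(x_1,x_2)$-plane, and let $\mathcal T=\{\dist(\cdot,\mathcal O)<1\}$. After a translation and a dilation we may assume $\supp\psi\subset\mathcal T$. Let $\theta(x)$ be the polar angle of $(x_1,x_2)$, and let $s(x)=\eta(\dist(x,\mathcal O)^2-1)$ with $0<\eta<|s_{k_0+1}|$. Put $\mathbf W(x)=W(s(x),\theta(x))$ in $\mathcal T$ and $\mathbf W=0$ elsewhere. Then $\mathbf W\in C_c^\infty(\R^n;\R^{192})$, and $\mathbf W\ne0$ in $\mathcal T$.

Near $\partial\mathcal T$ the gradients $\nabla s,\nabla\theta$ are nonzero and orthogonal. There $Z=D\mathbf W$ satisfies the linear equations
\[
 Z=S\otimes\nabla s+T\otimes\nabla\theta,\qquad S-\ii T-\mathcal AT=\widetilde{\mathcal B}\mathbf W,
\]
where $S:=Z\nabla s/|\nabla s|^2$ and $T:=Z\nabla\theta/|\nabla\theta|^2$. By Step 2, the homogeneous equations have a rigid solution space. Away from $\partial\mathcal T$ we can write $D\mathbf W=\mathcal B_1(x)\mathbf W$ with $\mathcal B_1$ smooth, since locally $\mathbf W\ne0$ or $\mathbf W\equiv0$. Multiply the two systems by the members of a partition of unity and impose both. This gives a system
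\[
 \bL_0(x)D\mathbf W=\mathcal B_0(x)\mathbf W\quad\text{on }\R^n
\]
with smooth coefficients and with $\ker\bL_0(x)$ rigid. Likewise $D\psi=\mathcal B_2(x)\mathbf W$ with $\mathcal B_2$ smooth.

\emph{Step 4: Removing the zero order terms.}
Let $\Phi=(\psi,\mathbf W,x_1\mathbf W,x_2\mathbf W)$. For a matrix with corresponding row blocks $(Z_*,Z_0,Z_1,Z_2)$, put $w=(Z_1-x_1Z_0)e_1$. Let $\bL(x)$ express the equations
\[
 Z_j-x_jZ_0=w\otimes e_j\ \ (j=1,2),\qquad\bL_0(x)Z_0=\mathcal B_0(x)w,\qquad Z_*=\mathcal B_2(x)w .
\]
They hold for $D\Phi(x)$, with $w=\mathbf W(x)$. For each $a$, take the minor formed by the $a$-th rows of $Z_1-x_1Z_0$ and $Z_2-x_2Z_0$ and the first two columns. The sum of these minors belongs to $\NL$ and equals $|w|^2$ on $\ker\bL(x)$. When $w=0$, the matrix is determined by $Z_0\in\ker\bL_0(x)$. So $\ker\bL(x)$ is rigid by (F).
\end{proof}

\section{The construction and the proof of Theorem \ref{lower}}

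Let $\Sigma$, $\delta$ and $\kappa$ be as in Definition \ref{acc}. Given $x\in\Sigma$ and $r<\kappa$, the curve starting at a point of $B(x,r/2)\setminus\Sigma$ meets $\partial B(x,r)$ at a point where $\delta\ge\kappa r/2$. So $\Sigma$ has no density points, and $|\Sigma|=0$.

\subsection{Profiles and cubes}
Put $\varrho=2\sqrt n$. Let $g$ be smooth, radial and nondecreasing in $|\xi|$, with $g=0$ for $|\xi|\le\varrho$ and $g=1$ for $|\xi|\ge2\varrho$. Let $\chi\in C_c^\infty(B(0,4\varrho))$ equal $1$ on $B(0,3\varrho)$. Take $\Phi$ and $\bL$ from Lemma \ref{plis} with $\psi(\xi)=\chi(\xi)\xi$. Fix $H\ge4\varrho$ with $\supp\Phi\subset B(0,H)$. All these objects depend only on $n$.

Let $\mathcal W$ be the family of maximal closed dyadic cubes $Q=x_Q+[-r_Q,r_Q]^n$ with $\dist(Q,\Sigma)\ge10Hr_Q$. These cubes tile $\R^n\setminus\Sigma$. Write $\xi_Q(x)=(x-x_Q)/r_Q$ and $B_Q=\{|\xi_Q|<H\}$. On $Q$ we have $|\xi_Q|\le\varrho/2$, and
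\begin{equation}\label{whitney}
 10Hr_Q\le\delta\le21Hr_Q\ \text{ on }Q,\qquad 9Hr_Q\le\delta\le22Hr_Q\ \text{ on }B_Q .
\end{equation}
Call $Q'$ a \emph{neighbour} of $Q$ if $B_Q\cap B_{Q'}\ne\emptyset$; this includes $Q'=Q$. In that case $r_{Q'}/r_Q\in\{\frac12,1,2\}$, and $\xi_Q(x_{Q'})$ lies in a finite set depending only on $n$. We can therefore split $\mathcal W$ into $J=J(n)$ \emph{colours} $\mathcal W_1,\dots,\mathcal W_J$ so that the neighbours of any one cube have distinct colours.

Apart from $|\Sigma|=0$, accessibility is used only in the next lemma. Its proof is a standard chain argument; compare \cite{DMRT}.

\begin{lemma}\label{flux}
There are fields $\ff_Q\in C^\infty_c(B(0,\varrho);\R^n)$, $Q\in\mathcal W$, only finitely many of them distinct, such that
\[
 \sum_Q(\dv\ff_Q)(\xi_Q(x))\ge\tfrac12\qquad\text{whenever }0<\delta(x)<\kappa/3 .
\]
\end{lemma}

\begin{proof}
Let $\zeta_Q$ be a partition of unity on $\R^n\setminus\Sigma$ with $\supp\zeta_Q\subset\{|\xi_Q|\le3\varrho/4\}$, $|D^l\zeta_Q|\le c_lr_Q^{-l}$ and $m_Q:=\int\zeta_Q\approx r_Q^n$. If $Q',Q''$ touch, both supports lie in $B_{Q'}$. Bogovski\u\i's solution of the divergence equation \cite{Bog} then gives $b_{Q',Q''}\in C_c^\infty(B_{Q'};\R^n)$ with
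\[
 \dv b_{Q',Q''}=\frac{\zeta_{Q'}}{m_{Q'}}-\frac{\zeta_{Q''}}{m_{Q''}},\qquad|D^lb_{Q',Q''}|\le cr_{Q'}^{1-n-l}\quad(l\le2).
\]
For each $Q$ with $\delta(x_Q)<\kappa$, let $\gamma$ be the curve starting at $x_Q$. Among the cubes meeting $\gamma$, choose a chain $Q=Q_0,Q_1,\dots,Q^*$ of distinct, consecutively touching cubes with $\gamma(1)\in Q^*$. Set
\[
 \ff=\sum_Qm_Q\sum_ib_{Q_i,Q_{i+1}} .
\]
If $Q'$ belongs to the chain of $Q$, then $Q\subset B(x_{Q'},Cr_{Q'})$ by Definition \ref{acc} and \eqref{whitney}. So the total coefficient of any $b_{Q',Q''}$ is at most $Cr_{Q'}^n$. Hence $\ff$ is smooth off $\Sigma$, and $|D^l\ff|\le C\delta^{1-l}$ for $l\le2$. Moreover
\[
 \dv\ff=\sum_{\delta(x_Q)<\kappa}\Bigl(\zeta_Q-\frac{m_Q}{m_{Q^*}}\zeta_{Q^*}\Bigr),
\]
which equals $1$ where $0<\delta<\kappa/3$, by \eqref{whitney}.

The fields $\xi\mapsto r_Q^{-1}(\zeta_Q\ff)(x_Q+r_Q\xi)$ are bounded in $C^2$ and supported in $\{|\xi|\le3\varrho/4\}$. They therefore contain a finite $\eps$-net for the $C^1$ norm. Let $\ff_Q$ be an element of the net within $\eps$ of the field belonging to $Q$. The supports have bounded overlap, so the claim holds for small $\eps$.
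\end{proof}

The \emph{type} of $Q$ is the list, over all neighbours $Q'$, of the colour of $Q'$, the ratio $r_{Q'}/r_Q$, the point $\xi_Q(x_{Q'})$ and the field $\ff_{Q'}$. There are finitely many types. We number them by positive integers and let $t_Q$ be the number of the type of $Q$.

\subsection{The map}
Define $u=\bigl(u^0,(u^{j,1},u^{j,2},u^{j,3},u^{j,4})_{1\le j\le J}\bigr)$ on $\R^n$ by $u^0=\kk$ and
\begin{align*}
 u^{j,1}&=x+\sum_{Q\in\mathcal W_j}r_Q\bigl(g(\xi_Q)-1\bigr)\xi_Q,&
 u^{j,2}&=\sum_{Q\in\mathcal W_j}r_Q(\chi\kk)(\xi_Q),\\
 u^{j,3}&=\sum_{Q\in\mathcal W_j}r_Q\ff_Q(\xi_Q),&
 u^{j,4}&=\sum_{Q\in\mathcal W_j}t_Qr_Q\Phi(\xi_Q).
\end{align*}
This map has $N_0(n)=n+J(3n+n_0)$ components. If $N>N_0(n)$, we append zero components. In each sum the terms have disjoint supports, vanish on $\Sigma$ and have uniformly bounded gradients. So $u$ is Lipschitz on bounded sets and smooth off $\Sigma$, and it satisfies (3) of Theorem \ref{lower}.

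For $Q\in\mathcal W_j$ we have $Du^{j,1}=0$ on $Q$ and $Du^{j,1}=I$ on $\{2\varrho<|\xi_Q|<H\}$. Every neighbourhood of a point of $\Sigma$ contains some ball $B_Q$. Hence $Du$ has no continuous representative there, and (2) holds.

Let $K$ be the closure of $Du(\Omega\setminus\Sigma)$. We split matrices $X$ into row blocks $X^0,X^{j,1},\dots,X^{j,4}$, as for $u$, and put $\mathbf x(X)=X^0e_1$. Every $X\in K$ has the following properties.
\begin{enumerate}
\item[(K1)] $X^0=D\kk(\mathbf x(X))$. If $\mathbf x(X)\notin\Sigma$, then $X=Du(\mathbf x(X))$.
\item[(K2)] If $\mathbf x(X)\in\Sigma$, then $\sum_j\tr X^{j,3}\ge\frac12$.
\item[(K3)] For each $j$, $X^{j,1}=0$ or $X^{j,3}=0$.
\item[(K4)] For each $j$, $\tr_2X^{j,1}\ge0$.
\end{enumerate}
Indeed, (K1) follows from \eqref{killing} and (K2) from Lemma \ref{flux}. Property (K3) holds because $g=0$ on $\supp\ff_Q$, and (K4) holds because $gI+\xi\otimes\nabla g$ is symmetric and positive semidefinite.

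\subsection{Local equations for $K$}
Let $K_j=\{X\in K:X^{j,1}\ne I\}$. For $X\in\Ma$ let $\pi_jX=(t,\xi)\in\R^{1+n}$, where $t$ is the top left entry of $X^{j,4}$ and $\xi=X^{j,2}e_1$. Let $\mathcal S_j$ be the linear space of those $X$ for which $X^{j,2}=D\kk(\xi)$ and the top $n\times n$ block of $X^{j,4}$ is $tI$. The sum $\omega_j\in\NL$ of $\tr_2$ of these two blocks satisfies, by \eqref{killing},
\begin{equation}\label{omj}
 \omega_j(Z)\ge|\pi_jZ|^2\qquad\text{for }Z\in\mathcal S_j .
\end{equation}

Suppose that $|\xi_Q(x)|\le2\varrho$ for some $Q\in\mathcal W_j$. This is the case whenever $Du^{j,1}(x)\ne I$. Then $X=Du(x)$ lies in $\mathcal S_j$, and $(t,\xi)=\pi_jX=(t_Q,\xi_Q(x))$. For each colour $j'$, the number $t$ tells us whether $Q$ has a neighbour $Q'$ of that colour. If it has one, $t$ also determines $\ff_{Q'}$ and the affine function expressing $\xi_{Q'}(x)$ in terms of $\xi$. Consequently $X$ satisfies the following equations.
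\begin{itemize}
\item $X^0\in D\kk(\R^n)$, and the appended rows vanish.
\item For each $j'$, the blocks $X^{j',1},X^{j',2},X^{j',3}$ equal smooth functions of $\xi\in\R^n$ determined by $t$.
\item For each $j'$, $\bL(\xi_{Q'})X^{j',4}=0$. If there is no $Q'$, then $X^{j',4}=0$ and we use $\bL(0)$ here.
\end{itemize}
The last equation holds whatever the value of $t_{Q'}$, which $t$ does not determine. This is the purpose of Lemma \ref{plis}.

Write these equations as $\bL_j(y)X=\Gamma_j(y)$, where $y=(t,\xi)$ and $\bL_j(y)$ is linear. They are defined for finitely many integers $t$, and for these $\ker\bL_j(y)$ is a product of rigid spaces, hence rigid. Extend $\bL_j$ and $\Gamma_j$ smoothly to all $y\in\R^{1+n}$, so that they are independent of $t$ near each of those integers. Since $K_j$ is relatively open in $K$, passing to limits gives
\begin{equation}\label{eqs}
 X\in K_j\ \Longrightarrow\ X\in\mathcal S_j,\quad\bL_j(\pi_jX)X=\Gamma_j(\pi_jX),\quad\ker\bL_j(\pi_jX)\text{ is rigid}.
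\end{equation}
With $\Pi_j$ the orthogonal projection onto $\mathcal S_j^\perp$, define
\[
 h(X)=\sum_{j=1}^J|X^{j,1}-I|^2\Bigl(|\Pi_jX|^2+\bigl|\bL_j(\pi_jX)X-\Gamma_j(\pi_jX)\bigr|^2\Bigr).
\]
Then $h$ is smooth and nonnegative, and it vanishes on $K$.

\begin{proof}[Proof of Theorem \ref{lower}]
We verify the hypotheses of Proposition \ref{ext}.

\emph{Step 1: Condition \textup{(a)}.}
Let $\mu$ and $A$ be as in (a). Since the forms in $\NL$ are quadratic,
\begin{equation}\label{cov}
 \int\omega(X-A)\dd\mu(X)=0\qquad\text{for all }\omega\in\NL .
\end{equation}
Take $\omega(Z)=\tr_2Z^0$. By (K1) and \eqref{killing}, $\mathbf x(X)=\mathbf x(A)$ for $\mu$-almost every $X$. If this point is not in $\Sigma$, then $\mu$ is a Dirac mass by (K1).

Otherwise (K2) shows that some $A^{j,3}$ has a nonzero row. By (K3), every minor formed from a row of $X^{j,3}$ and a row of $X^{j,1}$ vanishes on $K$, and hence also at $A$. So all rows of $A^{j,1}$ are parallel to that nonzero row. It follows that
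\[
 \int\tr_2X^{j,1}\dd\mu=\tr_2A^{j,1}=0 .
\]
By (K4), $\tr_2X^{j,1}=0$ almost everywhere, so $\mu$ is concentrated on $K_j\subset\mathcal S_j$. Now \eqref{cov} and \eqref{omj} show that $\pi_jX$ is almost everywhere equal to a constant $y$. By \eqref{eqs}, $X-A$ then lies in the rigid space $\ker\bL_j(y)$. One more application of \eqref{cov} gives $\mu=\delta_A$.

\emph{Step 2: Condition \textup{(b)}.}
Each $A\in K$ is a limit of values of $Du$ on cubes of a single colour $j$. Then $A^{j,1}=0$, so $A\in K_j$, and $y=\pi_jA=(t,\xi)$ has $|\xi|\le\varrho/2$. Consider the closed cone
\[
 \mathcal Z=\{Z\in\mathcal S_j:|\bL_j(y)Z|\le C|\pi_jZ|\}.
\]
For $B\in K_j$ and $y'=\pi_jB$, \eqref{eqs} gives
\[
 \bL_j(y)(B-A)=(\bL_j(y)-\bL_j(y'))B+\Gamma_j(y')-\Gamma_j(y).
\]
Since $K$ is bounded, $K_j-A\subset\mathcal Z$ if $C$ is large.

Next let $Z\in\ker h''(A)$. Every summand of $h$ is nonnegative and vanishes at $A$, and $|A^{j,1}-I|^2=n$. So $Z$ is annihilated by $\Pi_j$ and by the derivative at $A$ of $X\mapsto\bL_j(\pi_jX)X-\Gamma_j(\pi_jX)$. Hence $Z\in\mathcal Z$ if $C$ is large. Near $y$, one of our equations is simply $X^{j,1}=0$, because $|\xi|<\varrho$. Therefore we also have $Z^{j,1}=0$.

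Let $\omega_*\in\NL$ be positive on $\ker\bL_j(y)\setminus\{0\}$. On $\mathcal Z$ the form $\omega_j$ is nonnegative by \eqref{omj}, and it vanishes only at points of $\ker\bL_j(y)$. By (F), $M_1\omega_j+\omega_*>0$ on $\mathcal Z\setminus\{0\}$ for some $M_1$. Set
\[
 \omega(Z)=M_1\omega_j(Z)+\omega_*(Z)+M_2\tr_2Z^{j,1},\qquad M_2\ge0 .
\]
This form is positive on $\ker h''(A)\setminus\{0\}$. By (K4) and $A^{j,1}=0$, it is positive at $B-A$ for $B\in K_j\setminus\{A\}$. For $B\in K\setminus K_j$ we have $\tr_2(B-A)^{j,1}=\tr_2I\ge1$, so $\omega(B-A)>0$ once $M_2$ is large. This proves (b).

\emph{Step 3: Minimality and uniqueness.}
Let $F$ be given by Proposition \ref{ext}. Then $F\ge0$ and $F(Du)=0$ almost everywhere, so $u$ is a minimizer on every open $U\subset\Omega$. Any other minimizer $v\in u+W^{1,p}_0(U;\R^N)$ has $Dv\in K$ almost everywhere. The extension of $v-u$ by zero is then Lipschitz with compact support. By (K1) and \eqref{killing},
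\[
 0=\int_U\tr_2(Dv^0-Du^0)\dd x\ge\int_U|\mathbf x(Dv(x))-x|^2\dd x .
\]
By (K1) and $|\Sigma|=0$ we get $Dv=Du$ almost everywhere, so $v=u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dims}]
Dimension $n$ is excluded by Theorem \ref{upper}. A single point is accessible, which gives dimension $0$. For $0<d<n$ let $\beta=2^{-n/d}<1/2$ and $\mathcal Q=[-1,1]^n$. The maps $T_e(x)=\beta x+e/2$, $e\in\{\pm1\}^n$, send $\mathcal Q$ to disjoint cubes in its interior. Their attractor $\Sigma$ is a Cantor set of Hausdorff dimension $d$.

We check that $\Sigma$ is accessible. The set $\mathcal P=\mathcal Q\setminus\bigcup_e\operatorname{int}T_e(\mathcal Q)$ is compact, disjoint from $\Sigma$, and path connected since $n\ge2$. For a composition $T_w$ of $k$ of the maps, $\delta\ge c\beta^k$ on $T_w(\mathcal P)$. For small $\kappa$, every $x$ with $0<\delta(x)<\kappa$ lies in some $T_w(\mathcal P)$. Join $x$ to $\partial T_w(\mathcal Q)$ within $T_w(\mathcal P)$. This boundary lies in the copy of $\mathcal P$ of the previous generation, so we can continue in the same way until we reach $\mathcal P$. In generation $l$ the curve stays within $2\sqrt n\beta^l$ of $x$, and there $\delta\ge c\beta^l$. So $\Sigma$ is accessible, and Theorem \ref{lower} applies. By \eqref{dimred}, the resulting minimizer has $V(Du)\notin W^{s,2}_{\rm loc}$ whenever $2s>n-d$. Letting $d\to n$ gives the last assertion.
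\end{proof}

\begin{proof}[Proof of Corollary \ref{bdry}]
By the interior and exterior cone conditions, $\Sigma=\partial D$ is accessible. Apply Theorem \ref{lower} with a ball $\Omega\supset\overline D$, and take $U=D$. Every neighbourhood of a boundary point contains a ball $B_Q\subset D$, and on this ball some $Du^{j,1}$ takes both the values $0$ and $I$.
\end{proof}

\begin{remark}[A number of components independent of $n$]
Let $p=2$ and $n>2$. Regard a planar example as a function of $n$ variables, and use the integrand $F(z')+|z''|^2$, where $z'$ consists of the first two columns of $z$ and $z''$ of the others. The singular set is then locally $\Sigma\times\R^{n-2}$. So all dimensions in $[n-2,n)$ occur already with $N=N_0(2)$.
\end{remark}

\end{document}
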